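\documentclass[12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\bC{\mathbf{C}}
\newcommand\bZ{\mathbf{Z}}
\newcommand\bQ{\mathbf{Q}}
\newcommand\bA{\mathbf{A}}
\newcommand\bP{\mathbf{P}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fii{\mathfrak{i}}
\newcommand\fj{\mathfrak{j}}
\newcommand\fk{\mathfrak{k}}
\newcommand\fl{\mathfrak{l}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fp{\mathfrak{p}}
\newcommand\ft{\mathfrak{t}}
\newcommand\fz{\mathfrak{z}}
\newcommand\SL{\mathrm{SL}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}

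\title[Rational singularities and conjugacy classes]{Rational singularities, products of conjugacy classes, and characters of $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take two families of conjugacy classes in a complex simple group $G$, each of total dimension greater than $2\dim G$. We show that the map multiplying all these classes is flat and that its fibers have rational singularities. The classes are arbitrary, and the constant $2$ is optimal. In particular, the corresponding spaces of representations of a punctured sphere have rational singularities. We deduce bounds with asymptotically optimal exponent for the characters of $G(\bZ_p)$ and of $\SL_n(\bZ)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a simply connected almost simple complex algebraic group, with Lie algebra $\fg$. Call a finite family of conjugacy classes of $G$, repetitions allowed, {\it large} if the sum of their dimensions is greater than $2\dim G$. Our main result is:

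\begin{theorem}\label{thmMain}
Let $C_1,\ldots,C_r$ be conjugacy classes which can be divided into two large families. Then
$$
C_1\times\cdots\times C_r\to G,\qquad (h_1,\ldots,h_r)\mapsto h_1\cdots h_r,
$$
is flat, and its fibers are reduced and have rational singularities.

The statement becomes false, for some $G$, if the number $2$ in the definition of a large family is replaced by any smaller number.
\end{theorem}

The hypothesis holds whenever $\sum_i\dim C_i>4\dim G+\max_i\dim C_i$. We do not know if the last summand can be dropped. The classes need not be semisimple or generic.

The fiber over $1$ is the space of representations of the fundamental group of a sphere with $r$ punctures, with local monodromies in $C_1,\ldots,C_r$. For closed surfaces, Aizenbud-Avni \cite{AA} proved that the space of representations has rational singularities when the genus is high enough. Budur \cite{Bu} reached every genus $\ge 2$ for $\SL_n$, and Herbig-Schwarz-Seaton \cite{HSS} did so for all $G$. Genus two uses $4\dim G$ parameters. Theorem \ref{thmMain} says that about the same number suffices when all the parameters come from punctures.

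The proofs in \cite{Bu,HSS} use \'etale slices at closed orbits in an affine variety. Here, unless the classes are semisimple, there may be no such slices to work with, and our argument is of another kind. For punctured surfaces, Foth \cite{Fo} obtained rational singularities under a genericity condition on the eigenvalues, and Liebeck-Shalev-Tiep \cite{LST} estimated the dimensions of representation spaces of Fuchsian groups. Glazer-Hendel \cite{GH} showed that high enough convolution powers of any dominant morphism from a smooth variety to $G$ are flat with rational singularities.

The proof of Theorem \ref{thmMain} goes as follows. Let $R=\bC[t]/t^m$.
\begin{itemize}
\item We bound the symplectic volume of the part of a nilpotent orbit lying in an arbitrary ellipsoid. The tool is Berndtsson's convexity theorem \cite{Be}. This bounds the dimension of the set of jets of the orbit lying in an arbitrary lattice.
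\item We prove an inequality for lattices closed under the Lie bracket. It accounts for the semisimple part of a conjugacy class.
\item We combine the two. If $x$ is a general point of an invariant subvariety $Y\subset\fg\otimes R$, then the jets of a class $C$ which fix $x$ have codimension at least $\dim C\cdot\dim Y/(2\dim G)$. The optimal constant comes from having $\dim Y$ here, instead of the dimension of the orbit of $x$.
\item As in \cite{Bu}, we use the jet criterion of Musta\c{t}\u{a} \cite{Mu1}. We apply it to the kernel of the differential of the product map of one large family.
\item It follows that this product map sends smooth $p$-adic measures to $L^2$ functions. The convolution of two such functions is continuous, and \cite{AA} translates this into the theorem.
\end{itemize}

The same proof applies to moment maps. Define large families of adjoint orbits in $\fg$ by the same inequality.

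\begin{theorem}\label{thmLie}
Let $O_1,\ldots,O_r$ be adjoint orbits which can be divided into two large families. Then the sum map $O_1\times\cdots\times O_r\to\fg$ is flat, and its fibers are reduced and have rational singularities.
\end{theorem}

A handle can take the place of one of the two families:

\begin{theorem}\label{thmTorus}
Let $C_1,\ldots,C_r$ be a large family. Then
$$
G\times G\times C_1\times\cdots\times C_r\to G,\qquad (a,b,h_1,\ldots,h_r)\mapsto aba^{-1}b^{-1}h_1\cdots h_r,
$$
is flat, and its fibers are reduced and have rational singularities.
\end{theorem}

Closed surfaces control the degrees of the irreducible characters of compact $p$-adic groups \cite{AA,Bu}. Punctured spheres control their values. View $G$ as a Chevalley group scheme over $\bZ$, and for $d\ge1$ set
$$
k(d)=\left\lfloor \frac{2\dim G}{d}\right\rfloor+1 .
$$

\begin{theorem}\label{thmChar}
There is a constant $A$, depending only on $G$, with the following property. Let $p$ be a prime and $g\in G(\bZ_p)$. Suppose that $\Ad(g)-1$ has rank $d\ge1$ modulo $p$, and let $k=k(d)$. Then
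$$
\sum_\chi \chi(1)^2\left|\frac{\chi(g)}{\chi(1)}\right|^{2k}\le A ,
$$
where $\chi$ runs over the continuous irreducible complex characters of $G(\bZ_p)$. In particular, $|\chi(g)|\le A\,\chi(1)^{1-1/k}$ for all $\chi$. If $p$ is large enough in terms of $G$, then every element of $G(\bZ_p)$ is a product of $2k+1$ conjugates of $g$.
\end{theorem}

\begin{theorem}\label{thmSL}
Let $n\ge3$ and $G=\SL_n$. Let $\gamma\in\SL_n(\bZ)$ have a conjugacy class of dimension $d\ge1$ in $\SL_n(\bC)$. For every $\epsilon>0$ there is a constant $A$ such that
$$
|\chi(\gamma)|\le A\,\chi(1)^{1-1/k(d)+\epsilon}
$$
for the character $\chi$ of every irreducible complex representation of $\SL_n(\bZ)$ with finite image.
\end{theorem}

For a transvection, $1-1/k(d)=1-1/(n+2)$, and we will see that no exponent below $1-1/(n-1)$ is possible. For finite groups of Lie type, exponential character bounds are due to Bezrukavnikov-Liebeck-Shalev-Tiep \cite{BLST} and Larsen-Tiep \cite{LT}. The bound of \cite{LT} has no multiplicative constant, whereas ours depends on $G$. On the other hand, ours holds for all the quotients $G(\bZ/p^m)$ at once, and it uses no description of their characters.

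Section \ref{s2} treats nilpotent orbits, and Section \ref{s3} treats Lie lattices. Section \ref{s4} contains the main estimate on jets. In Section \ref{s5} we prove Theorems \ref{thmMain}-\ref{thmTorus}, apart from optimality. In Section \ref{s6} we prove optimality and Theorems \ref{thmChar} and \ref{thmSL}.

\section{Nilpotent orbits}\label{s2}

Throughout, $N=\dim\fg$ and $R=\bC[t]/t^m$ with $m\ge1$. For a complex scheme $X$ we denote by $X_R$ the jet scheme whose complex points are the $R$-points of $X$. If $X$ is smooth and irreducible, then so is $X_R$, and $\dim X_R=m\dim X$.

A {\it lattice} in a complex vector space $V$ is a $\bC[[t]]$-submodule $\Lambda\subset V[[t]]$ whose colength
$$
\col\Lambda=\dim_\bC V[[t]]/\Lambda
$$
is finite. We identify $R$-submodules of $V_R$ with lattices containing $t^mV[[t]]$.

In this section $\fg$ is any simple Lie algebra, $O\subset\fg$ is a nilpotent orbit of dimension $d>0$, and
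$$
c=\frac{d}{2N}.
$$
Let $\Omega$ be the top exterior power of the Kirillov-Kostant-Souriau form on $O$, and let $\mu=|\Omega|^2$ be the associated measure. Dilation by $z\in\bC^*$ multiplies $\Omega$ by $z^{d/2}$, and $\mu$ by $|z|^d$. An {\it ellipsoid} is a set $B=\{H\le1\}$, where $H$ is a positive definite Hermitian form on $\fg$.

\begin{theorem}\label{thmVol}
There is a constant $A$ such that
$$
\mu\big(O\cap(x+B)\big)\le A\cdot\vol(B)^{c}
$$
for all ellipsoids $B$ and all $x\in\fg$.
\end{theorem}

Inequalities of this form were introduced in harmonic analysis by Oberlin \cite{Ob}. The convexity argument below comes from the theory of anticanonically balanced metrics \cite{BBGZ}. For the relation of that theory with log canonical thresholds, see \cite{RTZ}. We need the following case of \cite[Theorem 1.2]{Be}.

\begin{theorem}[Berndtsson]\label{thmBe}
Let $\mathcal L$ be a line bundle on a projective manifold $Y$ such that $H^0(Y,K_Y\otimes \mathcal L)$ is spanned by one nonzero section $u$. Let $e^{-\phi_\tau}$, $\tau\in\bC$, be a smooth metric of semipositive curvature on the pullback of $\mathcal L$ to $Y\times\bC$. Then $-\log\int_Y|u|^2e^{-\phi_\tau}$ is a subharmonic function of $\tau$.
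\end{theorem}

\noindent{\it Proof of Theorem \ref{thmVol}.} Set $I(H)=\int_Oe^{-H}d\mu$.

{\it Step 1.} Let $G\times_P\fg_{\ge2}\to\overline O$ be the Jacobson-Morozov resolution. The form $\Omega$ extends to a regular form on it, by \cite{Hi,Pa}. The complement of the zero section is a $\bC^*$-bundle over the projective manifold $Y=G\times_P\bP(\fg_{\ge2})$. Top forms of weight $d/2$ on this bundle are the same as sections of $K_Y\otimes\mathcal O(d/2)$. So $\Omega$ defines such a section $u$.

Any other section is $u$ times a dilation-invariant regular function on $O$. The boundary of $O$ has codimension at least two in $\overline O$, so this function is integral over the graded ring $\bC[\overline O]$. Since it has degree zero, it is constant. Thus $u$ spans the space of sections.

A Hermitian form $H$ defines the metric $H^{-d/2}$ on $\mathcal O(d/2)$. Integrating along the fibers of the $\bC^*$-bundle, we see that $I(H)$ is a constant multiple of $\int_Y|u|^2H^{-d/2}$.

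{\it Step 2.} Fix $H_0$ invariant under a maximal compact subgroup of $G$. Given $H$, choose $H_0$-orthonormal coordinates in which $H=\sum e^{2a_i}|x_i|^2$ with $a_i$ real. Put $H_\tau=\sum|e^{a_i\tau}x_i|^2$. The function $\log H_\tau(x)$ is plurisubharmonic in $(x,\tau)$. By Theorem \ref{thmBe}, $-\log I(H_\tau)$ is subharmonic. It depends only on the real part of $\tau$, hence it is convex on the real line. Its derivative at $0$ is
$$
\frac{2}{I(H_0)}\sum_ia_i\int_O|x_i|^2e^{-H_0}d\mu .
$$
Since $\fg$ is an irreducible representation, Schur's lemma shows that these $N$ integrals are equal. So if $\sum a_i=0$, the derivative vanishes and $I(H)\le I(H_0)$. As $I(\lambda H)=\lambda^{-d/2}I(H)$, we obtain
$$
I(H)\le I(H_0)(\det H)^{-c}
$$
for all $H$. The volume of $B=\{H\le1\}$ is proportional to $1/\det H$, and $\mu(O\cap B)\le e\,I(H)$. This proves the theorem for $x=0$.

{\it Step 3.} Let $\rho=H(x)^{1/2}$. If $\rho\le1$, then $x+B\subset2B$ and we are done. Otherwise, choose numbers $z$ with $1\le|z|\le2$ and with mutual distances greater than $4/\rho$. We can find at least a constant times $\rho^2$ of them. The sets $O\cap z(x+B)$ are disjoint, and each has measure at least $\mu(O\cap(x+B))$. They all lie in one ellipsoid of volume at most a constant times $\rho^2\vol B$. By Step 2, $\mu(O\cap(x+B))$ is at most a constant times $\rho^{-2}(\rho^2\vol B)^c$. This suffices since $c<1$. $\hfill\Box$

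\begin{cor}\label{corNil}
Let $\Lambda\subset\fg_R$ be an $R$-submodule and $y\in\fg_R$. Then $O_R\cap(y+\Lambda)$ has codimension at least $c\cdot\col\Lambda$ in $O_R$.
\end{cor}

\begin{proof}
First let $\ell_1,\ldots,\ell_N$ be affine functions on $\fg$ with independent linear parts, and let $f=\ell_1\cdots\ell_N$. By Theorem \ref{thmVol},
$$
\mu\{x\in O\mid |\ell_i(x)|\le2^{-b_i}\text{ for all }i\}\le A'\,2^{-2c\sum b_i}
$$
for all $b\in\bZ^N$, with $A'$ independent of $b$. Summing over dyadic ranges, we find that $|f|^{-2c'}$ is locally integrable on $O$ for all $0<c'<c$. So the log canonical threshold of $f$ on $O$ is at least $c$. By Musta\c{t}\u{a}'s formula for this threshold \cite[Corollary 0.2]{Mu2}, the condition that $f$ vanishes to order $\ge a$ has codimension at least $ca$ in the jet schemes of $O$ of sufficiently high order.

By the theory of elementary divisors, $y+\Lambda$ is given by congruences $\ell_i(t;x)\equiv0\bmod t^{a_i}$, $1\le i\le N$. Here $a_i\le m$, $\sum a_i=\col\Lambda$, and the $\ell_i(t;\cdot)$ are affine functions with coefficients in $R$, whose linear parts are independent at $t=0$. For $\tau\in\bC$ let
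$$
W_\tau=\{x(t)\in O_R\mid \ell_i(\tau t;x(t))\equiv0\bmod t^{a_i}\text{ for all }i\}.
$$
By the first paragraph, $W_0$ has codimension at least $c\sum a_i$. Let $W$ be an irreducible component of $W_1=O_R\cap(y+\Lambda)$. The closure of
$$
\{(x(\tau t),\tau)\mid x\in W,\ \tau\in\bC\}
$$
is irreducible of dimension $\dim W+1$. Its fiber over $\tau=0$ is non-empty and lies in $W_0$. Hence $\dim W\le\dim W_0$.
\end{proof}

\section{Lie lattices}\label{s3}

For a lattice $\Lambda$ in $V$ and a subspace $W\subset V$, we write $\Lambda\cap W$ for the lattice $\Lambda\cap W[[t]]$ in $W$. Suppose that $V=V_0\oplus\cdots\oplus V_n$. Let $\Lambda_r$ be the projection of $\Lambda\cap(V_r\oplus\cdots\oplus V_n)$ to $V_r$, and let $\gr\Lambda=\bigoplus_r\Lambda_r$. If $\pi_{\le r}$ is the projection to $V_0\oplus\cdots\oplus V_r$, then
\begin{equation}\label{eqAdd}
\col\Lambda_0+\cdots+\col\Lambda_r=\col(\pi_{\le r}\Lambda).
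\end{equation}
In particular $\col\gr\Lambda=\col\Lambda$. A {\it Lie lattice} is a lattice in a Lie algebra which is closed under the bracket.

Fix a Cartan subalgebra $\ft$ of the simple Lie algebra $\fg$. Let $\fl\supset\ft$ be the reductive subalgebra given by a closed symmetric set of roots, and let $\fm$ be the sum of the other root spaces. Write $\fl=\fii\oplus\fj$, where $\fj$ is the sum of the center and of some of the simple ideals of $\fl$, and $\fii$ is the sum of the remaining simple ideals. Let $\pi_\fj:\fg\to\fj$ be the projection along $\fii\oplus\fm$. For a lattice $\fh$ in $\fg$ define
$$
\Delta(\fh)=\col(\pi_\fj\fh)-\col(\fh\cap\fm).
$$

\begin{prop}\label{propLat}
For every Lie lattice $\fh$ in $\fg$,
$$
\Delta(\fh)\le\frac{\dim\fj}{N}\col\fh .
$$
\end{prop}

\begin{proof}
{\it Step 1.} Consider an ordered decomposition of $\fg$ whose projections commute with $\pi_\fj$ and preserve $\fm$. Then $\pi_\fj(\gr\fh)\subset\gr(\pi_\fj\fh)$ and $\gr(\fh\cap\fm)\subset(\gr\fh)\cap\fm$. Therefore
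\begin{equation}\label{eqGr}
\Delta(\fh)\le\Delta(\gr\fh).
\end{equation}
Apply this to the root decomposition, ordered by a generic linear form on the root lattice. In this case $\gr\fh$ is again a Lie lattice. So we may assume that
$$
\fh=(\fh\cap\ft)\oplus\bigoplus_\alpha t^{f(\alpha)}\fg_\alpha[[t]],\qquad f(\alpha)\ge0 .
$$
If $\fl=\fg$, then $\fj$ is $0$ or $\fg$, and there is nothing to prove.

{\it Step 2.} Suppose that $\fl$ is maximal among the proper subalgebras of the above type. Let $i,j,q$ be the dimensions of $\fii,\fj,\fm$. By the Borel-de Siebenthal classification \cite{BdS}, see \cite[\S\S 8.10, 8.13]{Wo}, one of the following holds for the $\fl$-module $\fm$:

(a) $\fm$ is irreducible;

(b) $\fm=V\oplus V^*$, with $V$ irreducible and not self-dual;

(c) $\fl\subset\fg$ is of type $A_4\times A_4\subset E_8$, and $\fm$ is a sum of four irreducible modules of dimension $50$, none self-dual.

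Let $q_0$ be the least dimension of a nonzero self-dual submodule of $\fm$. So $q_0=q$ in cases (a) and (b), and $q_0=100$ in case (c). We claim that
\begin{equation}\label{eqCB}
\col(\pi_\fj\fh)\le\frac{2j}{q_0}\col(\fh\cap\fm).
\end{equation}

Take a compact real form of $\fg$ adapted to $\ft$, with its conjugation and its Hermitian metric. Choose unit root vectors $e_\alpha$ in $\fm$. Since $\fm+[\fm,\fm]$ is a nonzero ideal of $\fg$, the map
$$
\beta:\fm\otimes\fm\to\fj,\qquad x\otimes y\mapsto\pi_\fj[x,y],
$$
is surjective. Let $\Pi$ be the orthogonal projection onto $(\ker\beta)^\perp$, written as a matrix in the basis $e_\alpha\otimes e_{\alpha'}$. It has rank $j$. By the Cauchy-Binet formula, its principal $j\times j$ minors form a probability distribution on the sets $S$ of $j$ pairs $(\alpha,\alpha')$. The probability that $S$ contains a given pair is the corresponding diagonal entry $w_{\alpha\alpha'}$ of $\Pi$.

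If $S$ has positive probability, then the vectors $\beta(e_\alpha\otimes e_{\alpha'})$ with $(\alpha,\alpha')\in S$ form a basis of $\fj$. Since $\fh$ is closed under the bracket, this gives $\col(\pi_\fj\fh)\le\sum_S(f(\alpha)+f(\alpha'))$. Taking the average over $S$,
$$
\col(\pi_\fj\fh)\le\sum_{\alpha,\alpha'}w_{\alpha\alpha'}\big(f(\alpha)+f(\alpha')\big)=\sum_\alpha Q_{\alpha\alpha}f(\alpha),
$$
where the operator $Q$ on $\fm$ is the sum of the two partial traces of $\Pi$. It is positive semidefinite of trace $2j$. It commutes with $\fl$ and with the conjugation, so its eigenspaces are self-dual submodules. Hence its eigenvalues are at most $2j/q_0$. This proves (\ref{eqCB}).

{\it Step 3.} Still with $\fl$ maximal, we check that
\begin{equation}\label{eqNum}
\frac{2j}{q_0}\le\frac{N+j}{N-j}.
\end{equation}
In case (c), $j\le48$, so the left-hand side is less than $1$. In the other cases $q_0=q$ and $N=i+j+q$, so (\ref{eqNum}) is equivalent to $2ij\le q^2+iq$. Note that $\fl$ acts faithfully on $\fm$, because the kernel is an ideal of $\fg$.

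In case (b), write $V=U\otimes U'$, where $U$ and $U'$ are faithful modules over $\fii$ and $\fj$, of dimensions $u$ and $v$. Then $2ij\le2u^2v^2\le q^2$. In case (a), write $\fm=U\otimes U'$ in the same way. Now $U'$ is irreducible and self-dual, so $2j\le v(v+1)$. Together with $i\le u^2$, this gives $2ij\le iv^2+iv\le q^2+iq$.

Put $a=\col(\pi_\fj\fh)$ and $b=\col(\fh\cap\fm)$. By (\ref{eqCB}) and (\ref{eqNum}), $(N-j)a\le(N+j)b$. Thus
$$
a-b\le\frac jN(a+b)\le\frac jN\col\fh ,
$$
and the proposition holds for maximal $\fl$.

{\it Step 4.} For the general case we use induction on $N$. Choose a maximal $\fk\supset\fl$, and let $\fp$ be the sum of the root spaces outside $\fk$. Let $\fh'=\fh\cap\fk$, and let $\Delta'$ be the analog of $\Delta$ for $\fj\subset\fl\subset\fk$. By the shape of $\fh$ reached in Step 1,
$$
\Delta(\fh)=\Delta'(\fh')-\col(\fh\cap\fp).
$$
Write $\fk=\fk_0\oplus\cdots\oplus\fk_n$, with $\fk_0$ the center and the other summands simple. Then $\fj$ is the sum of the $\fj\cap\fk_r$, and it contains $\fk_0$. Put $\lambda_0=1$ and $\lambda_r=\dim(\fj\cap\fk_r)/\dim\fk_r$, and order the summands so that $\lambda_0\ge\lambda_1\ge\cdots\ge\lambda_n$.

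Each $\fh'_r$ is a Lie lattice in $\fk_r$. By (\ref{eqGr}) for this decomposition of $\fk$, by induction, and by (\ref{eqAdd}),
$$
\Delta'(\fh')\le\sum_r\lambda_r\col\fh'_r=\int_0^1\col(\pi_{\mathfrak a(\tau)}\fh)\,d\tau,
\qquad \mathfrak a(\tau)=\bigoplus_{\lambda_r>\tau}\fk_r .
$$
The maximal case, applied to $\mathfrak a(\tau)\subset\fk\subset\fg$, now gives
$$
\Delta(\fh)\le\int_0^1\frac{\dim\mathfrak a(\tau)}{N}\col\fh\;d\tau=\frac{\dim\fj}{N}\col\fh .
$$
\end{proof}

\section{Jets along conjugacy classes}\label{s4}

The jet scheme $G_R$ is a connected complex algebraic group with Lie algebra $\fg_R$. The coefficient of $t^{m-1}$ in the Killing form is a nondegenerate invariant bilinear form $\langle\,,\rangle$ on $\fg_R$. Orthogonal complements are taken with respect to it. If $C$ is a conjugacy class of $G$, then $C_R$ is a single conjugacy class of $G_R$, since the orbit map $G\to C$ is smooth. For $x\in\fg_R$ let $\fz_x$ be its centralizer in $\fg_R$, and let
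$$
C_R^x=\{h\in C_R\mid\Ad(h)x=x\}.
$$

\begin{prop}\label{propKey}
Let $Y\subset\fg_R$ be an irreducible, locally closed, $G_R$-stable subset. Then for general $x\in Y$,
$$
\codim(C_R^x,C_R)\ge\frac{\dim C}{2N}\dim Y .
$$
\end{prop}

\begin{proof}
After shrinking $Y$, we may assume that it is smooth and that $\dim\fz_x$ is constant on it. Let $I$ be an irreducible component of $\{(x,h)\in Y\times C_R\mid\Ad(h)x=x\}$ which dominates $Y$. We have to bound $\dim I-\dim Y$. By generic smoothness, we can replace $I$ by a dense $G_R$-stable open subset which is smooth over $Y$. Its non-empty fibers $I_x$ then have pure dimension $\dim I-\dim Y$.

Fix $g\in C$, viewed as a constant jet. Since $G_R$ is transitive on $C_R$, there is a point $(x,g)\in I$. Write the Jordan decomposition as $g=s\exp(e)$. Let $L$ be the centralizer of $s$, which is connected since $G$ is simply connected. Let $\fl$ be its Lie algebra, $\fm=(\Ad(s)-1)\fg$, and $O=\Ad(L)e$. Thus $\dim C=\dim\fm+\dim O$.

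{\it Step 1.} Let $\fh$ be the largest $R$-submodule of $\fg_R$ contained in $(T_xY)^\perp$. Then
\begin{equation}\label{eqCol}
\col\fh\ge\dim Y .
\end{equation}
Since $T_xY$ contains $[\fg_R,x]=\fz_x^\perp$, we have $\fh\subset\fz_x$.

Next we use an argument of Duflo-Vergne \cite{DV}. The rank of $\ad x$ is constant along $Y$, so $[\dot x,\fz_x]\subset[x,\fg_R]$ for every $\dot x\in T_xY$. Hence $\langle\dot x,[\fz_x,\fz_x]\rangle=0$. As $[\fz_x,\fz_x]$ is an $R$-module, it lies in $\fh$. Therefore $\fh$ is a Lie lattice.

Both Jordan components of $g$ fix $x$. So $\Ad(s)$ preserves $\fh$, and
$$
\fh=(\fh\cap\fl)\oplus(\fh\cap\fm).
$$

{\it Step 2.} We claim that for every $h\in I_x$,
\begin{equation}\label{eqInc}
\fz_x\cap(\Ad(h)-1)\fg_R\subset\fh .
\end{equation}
Since $C_R$ is homogeneous, $T_{(x,h)}I$ is spanned by the tangent space to the $G_R$-orbit and by vectors $(\dot x,0)$. For the latter, $\Ad(h)\dot x=\dot x$. As $I\to Y$ is smooth,
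$$
T_xY\subset[\fg_R,x]+\ker(\Ad(h)-1).
$$
So the left-hand side of (\ref{eqInc}) is orthogonal to $T_xY$. It is an $R$-module, which proves the claim.

{\it Step 3.} Let $S$ be the conjugacy class of $s$. Taking the semisimple part is a morphism $\sigma:C_R\to S_R$, and it sends $I_x$ to $S_R^x$. As in \cite{Ri}, the tangent space to $S_R^x$ at $s$ lies in $\fz_x\cap\fm_R$. Since $\fm\subset(\Ad(g)-1)\fg$, this is contained in $\fh\cap\fm_R$ by (\ref{eqInc}). Thus $S_R^x$ has codimension at least $\col(\fh\cap\fm)$ in $S_R$ at the point $s$.

The fiber $\sigma^{-1}(s)$ consists of the elements $h=s\exp(e')$ with $e'\in O_R$. By the Jacobson-Morozov theorem, $e\in[e,\fl]=(\Ad(g)-1)\fl$. Conjugating by $L_R$, we get $e'\in(\Ad(h)-1)\fg_R$. If $h\in I_x$, then also $e'\in\fz_x$, and so $e'\in\fh$ by (\ref{eqInc}). Computing the dimension of $I_x$ at $g$ by means of $\sigma$, we obtain
\begin{equation}\label{eqSplit}
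\codim(I_x,C_R)\ge\col(\fh\cap\fm)+\codim(O_R\cap\fh,O_R).
\end{equation}

{\it Step 4.} Write $\fl=\fl_0\oplus\cdots\oplus\fl_n$, with $\fl_0$ the center and the other summands simple. Then $O$ is a product of nilpotent orbits $O_r\subset\fl_r$, $r\ge1$. Put $\delta_0=0$ and $\delta_r=\dim O_r/\dim\fl_r$, and order the summands so that $\delta_0\le\delta_1\le\cdots\le\delta_n$. Let $\Lambda=\fh\cap\fl$.

Once the components of $e'\in O_R\cap\fh$ of index less than $r$ are given, the component of index $r$ lies in a single coset of $\Lambda_r$. So Corollary \ref{corNil} and (\ref{eqAdd}) give
$$
\codim(O_R\cap\fh,O_R)\ge\frac12\sum_r\delta_r\col\Lambda_r
=\frac12\int_0^1\big(\col\Lambda-\col(\pi_{\fj(\tau)}\fh)\big)\,d\tau ,
$$
where $\fj(\tau)=\bigoplus_{\delta_r\le\tau}\fl_r$. Let $\Delta_\tau$ be the function of Section \ref{s3} for $\fj(\tau)\subset\fl\subset\fg$. Since $\col\fh=\col\Lambda+\col(\fh\cap\fm)$, we deduce from (\ref{eqSplit}) and Proposition \ref{propLat} that
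$$
\codim(I_x,C_R)\ge\frac12\int_0^1\big(\col\fh-\Delta_\tau(\fh)\big)\,d\tau
\ge\frac{\col\fh}{2N}\int_0^1\big(N-\dim\fj(\tau)\big)\,d\tau .
$$
The last integral equals $\dim\fm+\sum_r\delta_r\dim\fl_r=\dim C$. We conclude by (\ref{eqCol}).
\end{proof}

The passage from jets to singularities is provided by \cite[Theorem 0.1]{Mu1}:

\begin{theorem}[Musta\c{t}\u{a}]\label{thmMus}
A reduced and irreducible local complete intersection over $\bC$ has rational singularities if and only if all its jet schemes are irreducible.
\end{theorem}

Let $\Phi:X\to\mathcal G$ be a morphism from a smooth variety to an algebraic group. Its differential, followed by right translation to the identity, is a morphism $\theta:TX\to\mathrm{Lie}(\mathcal G)$, linear on the fibers of $TX$. Let $T(\Phi)$ be the scheme $\theta^{-1}(0)$.

\begin{prop}\label{propT}
Let $C_1,\ldots,C_r$ be a large family, let $X=C_1\times\cdots\times C_r$, and let $\Phi:X\to G$ be the product map. Then $T(\Phi)$ is a variety of dimension $2\dim X-N$ with rational singularities. The same holds for the sum map of a large family of adjoint orbits.
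\end{prop}

\begin{proof}
For $h=(h_1,\ldots,h_r)\in X_R$, the image of $\theta$ on the fiber over $h$ is
$$
\sum_i\Ad(h_1\cdots h_{i-1})(1-\Ad(h_i))\,\fg_R .
$$
By induction on $i$, its orthogonal complement is the space of $x\in\fg_R$ fixed by all the $h_i$. Let $j(h)$ be the dimension of this space, and let $X^{(j)}\subset X_R$ be the locus where $j(h)=j$. The fibers of $T(\Phi)_R\to X_R$ over $X^{(j)}$ are vector spaces of dimension $m(\dim X-N)+j$.

Consider
$$
Z=\{(h,x)\in X_R\times(\fg_R\setminus\{0\})\mid\Ad(h_i)x=x\text{ for all }i\}.
$$
By Noetherian induction, $\fg_R\setminus\{0\}$ is a finite union of irreducible, locally closed, $G_R$-stable sets $Y$ on which the bound of Proposition \ref{propKey} holds at every point and for every $C_i$. Each $Y$ has positive dimension, since $\fg_R$ has no center. The family is large, so the part of $Z$ over $Y$ has dimension at most
$$
\dim X_R+\dim Y-\frac{\sum_i\dim C_i}{2N}\dim Y<\dim X_R .
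$$
Projecting $Z$ to $X_R$, we find that $\dim X^{(j)}+j<\dim X_R$ for all $j>0$.

It follows that $X^{(0)}$ is open and dense. The part of $T(\Phi)_R$ over it is irreducible of dimension $m(2\dim X-N)$, and the rest has smaller dimension. But $T(\Phi)_R$ is cut out by $mN$ equations in the smooth variety $(TX)_R$, so it has no component of smaller dimension. Hence $T(\Phi)_R$ is irreducible for all $m$.

For $m=1$ this says that $T(\Phi)$ is an irreducible local complete intersection. It is smooth over $X^{(0)}$, so it is reduced. Now Theorem \ref{thmMus} applies.

Let $y\in\fg$. For small $\epsilon\ne0$, the element $g=\exp(\epsilon y)$ has the same centralizer in $G$ as $y$, and $\ker(\Ad(g)-1)=\ker\ad y$. So the orbit of $y$ is equivariantly isomorphic to the class of $g$, and the jets commuting with a given $x\in\fg_R$ correspond to the jets fixing $x$. For the sum map, the orthogonal complement of the image of $\theta$ over $(y_1,\ldots,y_r)$ is the common centralizer of the $y_i$. Thus the function $j$ is the same as for the corresponding classes, and the same argument applies.
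\end{proof}

\section{Representations of punctured surface groups}\label{s5}

Following \cite{AA}, a morphism between smooth varieties in characteristic zero is {\it (FRS) at $x$} if the fiber through $x$ has the expected dimension at $x$, and is reduced with rational singularities there. The first condition is equivalent to flatness at $x$. The (FRS) locus is open by Elkik \cite[Th\'eor\`eme 4]{El}, and its formation commutes with extension of the ground field. A {\it Schwartz measure} on a $p$-adic manifold is a compactly supported measure which is locally a multiple of a Haar measure in some chart. We recall \cite[Theorem III]{AA}:

\begin{theorem}[Aizenbud-Avni]\label{thmAA}
A morphism $\varphi:X\to Y$ of smooth irreducible varieties over a $p$-adic field $F$ is (FRS) if and only if, for every finite extension $E/F$, the push-forward of every Schwartz measure on $X(E)$ has continuous density.
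\end{theorem}

Let $\mathcal G$ be either $G$ or the additive group $\fg$. For a morphism $\Phi:X\to\mathcal G$ from a smooth irreducible complex variety, define
$$
\widetilde\Phi:X\times X\to\mathcal G,\qquad\widetilde\Phi(h,h')=\Phi(h)\Phi(h')^{-1}.
$$
The next two lemmas turn Proposition \ref{propT} into an $L^2$ bound. The principle that the Jacobian of a map controls the integrability of push-forward measures is due to Glazer-Hendel-Sodin \cite{GHS}.

\begin{lemma}\label{lemDiag}
If $T(\Phi)$ is a variety of dimension $2\dim X-N$ with rational singularities, then $\widetilde\Phi$ is (FRS) at every point of the diagonal.
\end{lemma}

\begin{proof}
Let $\mathcal X\to\bA^1$ be the deformation of $X\times X$ to the normal bundle of the diagonal. Let $\mathcal Y\to\bA^1$ be the deformation of $\mathcal G$ to its tangent space at the identity. Both are smooth varieties. Since $\widetilde\Phi$ sends the diagonal to the identity, it induces a morphism $\mathcal X\to\mathcal Y$. This morphism is $\widetilde\Phi\times\mathrm{id}$ over $\bA^1\setminus\{0\}$, and it is $\theta$ over $0$.

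One of its fibers is $T(\Phi)$. So it is (FRS) on an open set containing the zero section of $TX$. For each $h\in X$, this open set meets the curve $\{(h,h)\}\times\bA^1\subset\mathcal X$ over $0$, hence also over some other point of $\bA^1$. Therefore $\widetilde\Phi$ is (FRS) at $(h,h)$.
\end{proof}

\begin{lemma}\label{lemConv}
Let $\Phi_i:X_i\to\mathcal G$, $i=1,2$, be such that each $\widetilde\Phi_i$ is (FRS) along the diagonal. Then
$$
X_1\times X_2\to\mathcal G,\qquad(h_1,h_2)\mapsto\Phi_1(h_1)\Phi_2(h_2),
$$
is (FRS).
\end{lemma}

\begin{proof}
All the data are defined over a finitely generated field, which we embed in a $p$-adic field $F$. Let $E/F$ be a finite extension. The group $\mathcal G(E)$ is unimodular.

We first show that $\nu=(\Phi_i)_*\xi$ has a density in $L^2(\mathcal G(E))$ for every Schwartz measure $\xi$ on $X_i(E)$. By linearity, we may assume that $\xi$ is positive and that its support $U$ is so small that $U\times U$ lies in the (FRS) locus of $\widetilde\Phi_i$. Let $\check\nu$ be the image of $\nu$ under inversion. By Theorem \ref{thmAA}, $\nu*\check\nu=(\widetilde\Phi_i)_*(\xi\times\xi)$ has a density bounded by some $A$. If $e_K$ is the Haar probability measure of a compact open subgroup $K$, then
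$$
\|e_K*\nu\|_2^2=(e_K*\nu*\check\nu*e_K)(1)\le A .
$$
As $K$ shrinks, $e_K*\nu$ converges weakly to $\nu$. So $\nu\in L^2$.

Every Schwartz measure on $X_1(E)\times X_2(E)$ is a finite sum of products $\xi_1\times\xi_2$. The push-forward of such a product is the convolution of two $L^2$ functions, hence it has continuous density. We conclude by Theorem \ref{thmAA}.
\end{proof}

\noindent{\it Proof of Theorem \ref{thmMain}, first part, and of Theorem \ref{thmLie}.} The isomorphism $C\times C'\to C'\times C$ sending $(h,h')$ to $(hh'h^{-1},h)$ preserves the product. So we may reorder the classes, and assume that the two large families are $C_1,\ldots,C_a$ and $C_{a+1},\ldots,C_r$. By Proposition \ref{propT} and Lemma \ref{lemDiag}, their product maps satisfy the hypothesis of Lemma \ref{lemConv}. The same argument with $\mathcal G=\fg$ applies to adjoint orbits. $\hfill\Box$

\smallskip
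\noindent{\it Proof of Theorem \ref{thmTorus}.} Let $\Phi_1:G\times G\to G$ be the commutator map. The fiber of $\widetilde\Phi_1$ over $1$ is the scheme of representations in $G$ of the fundamental group of a closed surface of genus two. It is a complete intersection of dimension $3N$ with rational singularities, by \cite{Bu} for $\SL_n$ and by \cite{HSS} in general. So $\widetilde\Phi_1$ is (FRS) along the diagonal. Apply Lemma \ref{lemConv}, with $\Phi_2$ the product map of the large family. $\hfill\Box$

\section{Consequences}\label{s6}

We use the following uniform estimate \cite[Theorem A]{CGH}.

\begin{theorem}[Cluckers-Glazer-Hendel]\label{thmCGH}
Let $\varphi:X\to Y$ be a dominant morphism of schemes of finite type over $\bZ$. Suppose that $X_\bQ$ and $Y_\bQ$ are smooth and geometrically irreducible, and that $\varphi_\bQ$ is (FRS). Then there is a constant $A$ such that, for all primes $p$ and all $m\ge1$, every fiber of $X(\bZ/p^m)\to Y(\bZ/p^m)$ has at most $A\,p^{m(\dim X_\bQ-\dim Y_\bQ)}$ elements.
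\end{theorem}

For $k\ge1$ consider the word
$$
w_k(g;x_1,\ldots,x_{2k})=\prod_{i=1}^kx_igx_i^{-1}\prod_{i=k+1}^{2k}x_ig^{-1}x_i^{-1}.
$$
If $g$ lies in a finite group $\Gamma$, then by the formula of Frobenius the equation $w_k(g;x)=1$ has
\begin{equation}\label{eqFrob}
|\Gamma|^{2k-1}\sum_\chi\chi(1)^2\left|\frac{\chi(g)}{\chi(1)}\right|^{2k}
\end{equation}
solutions in $\Gamma^{2k}$. We will take $\Gamma=G(\bZ/p^m)$, whose order is at least $2^{-N}p^{mN}$.

A non-trivial irreducible character of $G(\bZ_p)$ has degree at least $(p-1)/2$. Indeed, $G(\bZ_p)$ is generated by its root subgroups, and a non-trivial character of a root subgroup has at least $(p-1)/2$ conjugates under the maximal torus.

\smallskip
\noindent{\it Proof of Theorem \ref{thmChar}.} There are finitely many possible values of $d$, so we fix one. Let $U\subset G$ be the open subscheme over $\bZ$ where $\Ad(g)-1$ has rank at least $d$. Consider
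$$
\varphi:U\times G^{2k}\to U\times G,\qquad(g,x)\mapsto(g,w_k(g;x)).
$$
The classes of $g\in U(\bC)$ and of $g^{-1}$ have dimension at least $d$, and $kd>2N$. Orbit maps are smooth. So by Theorem \ref{thmMain}, every non-empty complex fiber of $\varphi$ has the expected dimension and has rational singularities. Thus $\varphi_\bQ$ is (FRS).

Apply Theorem \ref{thmCGH} to the fiber over $(g,1)$. By (\ref{eqFrob}), the sum over the irreducible characters of $G(\bZ/p^m)$ is bounded by a constant $A\ge1$ independent of $p$, $m$ and $g$. Letting $m$ tend to infinity gives the first assertion. A single term of the sum gives $|\chi(g)|\le A^{1/2k}\chi(1)^{1-1/k}$.

The product of $2k+1$ independent Haar-random conjugates of $g$ has density
$$
y\mapsto\sum_\chi\chi(1)\left(\frac{\chi(g)}{\chi(1)}\right)^{2k+1}\overline{\chi(y)} .
$$
This series converges uniformly, and it differs from $1$ by at most $A^2((p-1)/2)^{-1/k}$. So for large $p$ the density is positive everywhere. The set of products of $2k+1$ conjugates of $g$ is then dense. Being compact, it is all of $G(\bZ_p)$. $\hfill\Box$

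\smallskip
\noindent{\it Proof of Theorem \ref{thmSL}.} Let $k=k(d)$. By Theorem \ref{thmMain}, $w_k(\gamma;\cdot):G^{2k}\to G$ is (FRS) over $\bQ$. By Theorem \ref{thmCGH} and (\ref{eqFrob}), there is $A_0\ge1$ such that
\begin{equation}\label{eqLoc}
|\chi_p(\gamma)|\le A_0\,\chi_p(1)^{1-1/k}
\end{equation}
for all primes $p$ and all irreducible characters $\chi_p$ of $\SL_n(\bZ_p)$.

By the congruence subgroup property \cite{BMS}, $\chi$ is a product of such characters $\chi_p$, over finitely many distinct primes. We can omit the trivial factors. For the others $\chi_p(1)\ge(p-1)/2$, so $A_0\le\chi_p(1)^\epsilon$ unless $p$ belongs to a finite set which depends only on $A_0$ and $\epsilon$. Multiplying the bounds (\ref{eqLoc}) proves the theorem. $\hfill\Box$

\begin{lemma}\label{lemSharp}
Let $n\ge3$, let $p$ be a prime, and let $\gamma=1+E_{12}$. If $b\ge0$ and $|\chi(\gamma)|\le A\,\chi(1)^b$ for all irreducible characters $\chi$ of $\SL_n(\bZ_p)$, then $b\ge1-1/(n-1)$.
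\end{lemma}

\begin{proof}
The set $\bP^{n-1}(\bZ/p^m)$ has at most $2p^{m(n-1)}$ points, and $\gamma$ fixes at least $p^{m(n-2)}$ of them. There are $m+1$ orbits on pairs of points, indexed by the largest $i\le m$ such that the two points agree modulo $p^i$. So the permutation character is a sum of at most $m+1$ irreducible characters. Hence
$$
p^{m(n-2)}\le(m+1)\,A\,\big(2p^{m(n-1)}\big)^b
$$
for all $m$, and the claim follows.
\end{proof}

\noindent{\it Proof of Theorem \ref{thmMain}, second part.} Suppose that the first part holds with a number $\kappa>0$ in place of $2$. The class of $\gamma=1+E_{12}$ in $\SL_n$ has dimension $2n-2$. Let $k=\lfloor\kappa(n+1)/2\rfloor+1$, so that $k(2n-2)>\kappa(n^2-1)$. Then $w_k(\gamma;\cdot)$ is (FRS), and (\ref{eqLoc}) holds with this $k$. By Lemma \ref{lemSharp}, $k\ge n-1$. Since this holds for all $n\ge3$, we have $\kappa\ge2$. $\hfill\Box$

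\begin{thebibliography}{BBGZ}

\bibitem[AA]{AA} A. Aizenbud, N. Avni, Representation growth and rational singularities of the moduli space of local systems. Invent. Math. 204 (2016). arXiv:1307.0371.

\bibitem[BMS]{BMS} H. Bass, J. Milnor, J.-P. Serre, Solution of the congruence subgroup problem for $\SL_n$ $(n\ge3)$ and $\mathrm{Sp}_{2n}$ $(n\ge2)$. Publ. Math. IH\'ES 33 (1967).

\bibitem[BBGZ]{BBGZ} R. Berman, S. Boucksom, V. Guedj, A. Zeriahi, A variational approach to complex Monge-Amp\`ere equations. Publ. Math. IH\'ES 117 (2013).

\bibitem[Be]{Be} B. Berndtsson, Curvature of vector bundles associated to holomorphic fibrations. Ann. of Math. 169 (2009).

\bibitem[BLST]{BLST} R. Bezrukavnikov, M. Liebeck, A. Shalev, P. H. Tiep, Character bounds for finite groups of Lie type. Acta Math. 221 (2018).

\bibitem[BdS]{BdS} A. Borel, J. de Siebenthal, Les sous-groupes ferm\'es de rang maximum des groupes de Lie clos. Comment. Math. Helv. 23 (1949).

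\bibitem[Bu]{Bu} N. Budur, Rational singularities, quiver moment maps, and representations of surface groups. arXiv:1809.05180.

\bibitem[CGH]{CGH} R. Cluckers, I. Glazer, Y. Hendel, A number theoretic characterization of $E$-smooth and (FRS) morphisms: estimates on the number of $\bZ/p^k\bZ$-points. arXiv:2103.00282.

\bibitem[DV]{DV} M. Duflo, M. Vergne, Une propri\'et\'e de la repr\'esentation coadjointe d'une alg\`ebre de Lie. C. R. Acad. Sci. Paris 268 (1969).

\bibitem[El]{El} R. Elkik, Singularit\'es rationnelles et d\'eformations. Invent. Math. 47 (1978).

\bibitem[Fo]{Fo} P. Foth, Geometry of moduli spaces of flat bundles on punctured surfaces. arXiv:alg-geom/9703004.

\bibitem[GH]{GH} I. Glazer, Y. Hendel, On singularity properties of convolutions of algebraic morphisms - the general case. J. London Math. Soc. 103 (2021).

\bibitem[GHS]{GHS} I. Glazer, Y. Hendel, S. Sodin, Integrability of pushforward measures by analytic maps. arXiv:2202.12446.

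\bibitem[HSS]{HSS} H.-C. Herbig, G. Schwarz, C. Seaton, When does the zero fiber of the moment map have rational singularities? arXiv:2108.07306.

\bibitem[Hi]{Hi} V. Hinich, On the singularities of nilpotent orbits. Israel J. Math. 73 (1991).

\bibitem[LT]{LT} M. Larsen, P. H. Tiep, Uniform character bounds for finite classical groups. arXiv:2403.09046.

\bibitem[LST]{LST} M. Liebeck, A. Shalev, P. H. Tiep, Character ratios, representation varieties and random generation of finite groups of Lie type. arXiv:1807.08842.

\bibitem[Mu1]{Mu1} M. Musta\c{t}\u{a}, Jet schemes of locally complete intersection canonical singularities. Invent. Math. 145 (2001).

\bibitem[Mu2]{Mu2} M. Musta\c{t}\u{a}, Singularities of pairs via jet schemes. J. Amer. Math. Soc. 15 (2002).

\bibitem[Ob]{Ob} D. Oberlin, Convolution with measures on hypersurfaces. Math. Proc. Cambridge Philos. Soc. 129 (2000).

\bibitem[Pa]{Pa} D. Panyushev, Rationality of singularities and the Gorenstein property for nilpotent orbits. Funct. Anal. Appl. 25 (1991).

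\bibitem[Ri]{Ri} R. Richardson, Conjugacy classes in Lie algebras and algebraic groups. Ann. of Math. 86 (1967).

\bibitem[RTZ]{RTZ} Y. Rubinstein, G. Tian, K. Zhang, Basis divisors and balanced metrics. arXiv:2008.08829.

\bibitem[Wo]{Wo} J. Wolf, Spaces of constant curvature. Sixth edition, AMS Chelsea, 2011.

\end{thebibliography}

\end{document}
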